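\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rque}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Z}{\mathcal Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\ee}{\mathbf e}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The quasineutral and strong magnetic field limit\\ for warm ions in an arbitrary magnetic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Vlasov-Poisson system for ions with massless electrons, in a strong external magnetic field of arbitrary geometry. The Larmor radius $\epsilon$ and the Debye length $\delta$ tend to zero with no relation between them. For large, well-prepared, compactly supported data satisfying pointwise stability conditions, we prove uniform Sobolev bounds and convergence at rate $\epsilon+\delta^2$ to the quasineutral drift-kinetic equation, as long as the limit solution stays regular and stable. The conditions hold for truncated local Maxwellians with arbitrary density, temperature and parallel flow. The main obstacle is the presence of undamped Bernstein waves. We overcome it by splitting perturbations according to their phase velocity along the field.
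\end{abstract}

\section{Introduction}

\subsection{Physical motivation}

Two lengths in a magnetically confined plasma are much smaller than the device: the Larmor radius of the ions and the Debye length. The reduced kinetic models of fusion theory dispose of both. They replace each ion by its guiding centre, and the Poisson equation by local neutrality. Han-Kwan \cite{HK} set out to derive such models rigorously and to determine their range of validity. He justified the joint limit for cold ions in a constant magnetic field. In a tokamak, however, the ions are hot and the field lines are curved. This is the situation that we treat.

We keep the model of \cite{HK}, with electrons following the Maxwell-Boltzmann law. In dimensionless variables (see the Annex), for $x\in\mathbb T^3$ and $v\in\R^3$, it reads
\begin{equation}\tag{S}\label{S}
\left\{\begin{array}{l}
\displaystyle\partial_tf+v\cdot\nabla_xf+\Big(-\nabla_xV+\frac{v\wedge B(x)}\epsilon\Big)\cdot\nabla_vf=0,\\[2mm]
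\displaystyle-\delta^2\Delta_xV=\int f\,dv-d(x)e^V .
\end{array}\right.
\end{equation}
The function $d>0$ is smooth. The field $B$ is smooth, divergence free and nowhere zero, and nothing else is assumed about it.

\begin{rque}
Tokamak fields are included. In cylindrical coordinates $(R,\varphi,Z)$, take the axisymmetric field $B=\nabla\psi\wedge\nabla\varphi+I\nabla\varphi$. Let $\psi=R^2/2$ and $I=0$ outside a compact subset of $\{R>0\}$, and $I\ne0$ at the critical points of $\psi$ in $\{R>0\}$. This field is constant outside a compact set, so it can be periodized.
\end{rque}

\subsection{Quasineutral limit with a strong magnetic field}

\subsubsection{Formal derivation of the drift-kinetic equation}

Set $\Omega=|B|$, $b=B/\Omega$, $\partial_\parallel=b\cdot\nabla_x$, $v_\parallel=v\cdot b$ and $v_\perp=v-v_\parallel b$. The gyration, its generator and the gyroaverage are
\[
v_\theta=v_\parallel b+\cos\theta\,v_\perp+\sin\theta\,v\wedge b,\qquad \Theta=(v\wedge b)\cdot\nabla_v,\qquad \Pi g=\frac1{2\pi}\int_0^{2\pi}g(x,v_\theta)\,d\theta .
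\]
A function $g$ is \emph{gyrotropic} if $\Theta g=0$. On functions with $\Pi g=0$, the operator $\Theta$ has the inverse $g\mapsto\frac1{2\pi}\int_0^{2\pi}\theta\,g(x,v_\theta)\,d\theta$, which is bounded on each $C^l$. The Vlasov operator is
\[
\T=\T_V+\epsilon^{-1}\Omega\,\Theta,\qquad \T_V=\partial_t+v\cdot\nabla_x-\nabla_xV\cdot\nabla_v .
\]
If $(f,V)\to(F,V^0)$ as $\epsilon,\delta\to0$, we expect $\Theta F=0$ and $\Pi\T_{V^0}F=0$. Write $F$ as a function of $(t,x,v_\parallel,\mu)$, where $\mu=|v_\perp|^2/(2\Omega)$ is the magnetic moment. Using $\Pi(v_\perp\otimes v_\perp)=\frac12|v_\perp|^2(\mathrm{Id}-b\otimes b)$ and $\operatorname{div}b=-\partial_\parallel\log\Omega$, we find
\begin{equation}\tag{DK}\label{DK}
\partial_tF+v_\parallel\partial_\parallel F-\partial_\parallel\big(V^0+\mu\Omega\big)\,\partial_{v_\parallel}F=0,\qquad de^{V^0}=\int F\,dv .
\end{equation}
This is the quasineutral drift-kinetic equation. Its force is one derivative less regular than $F$.

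\subsubsection{Earlier results}

Without magnetic field, the quasineutral limit is known for analytic data \cite{Gr}, for exponentially small rough perturbations of them \cite{HKI}, and for monokinetic data \cite{Br,HK}. For unstable profiles it fails in Sobolev spaces \cite{HKH}, and the limit equation is ill posed \cite{HKN}. The work closest to ours is that of Han-Kwan and Rousset \cite{HKR}. They proved the limit for ions in Sobolev spaces under a Penrose condition, with $B=0$ and the linearized Maxwell-Boltzmann law. Bian and Grenier \cite{BG} recently treated electrons in dimension one. See \cite{Ia} for a survey.

For a fixed Debye length, the strong field limit goes back to \cite{FS,GSR1}. Curved field lines are treated formally in \cite{DF}, and rigorously in \cite{FR} for a given or smoothed electric field.

The joint limit was studied in \cite{GSR2,HK} for constant fields, and in \cite{BCY} for a non-uniform field. These results concern monokinetic limits. A kinetic limit is obtained in \cite{HK10} for a modified system, in a different scaling. We know of no derivation of \eqref{DK} from \eqref{S} for large warm data of finite regularity, even when $B$ is constant.

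\subsubsection{Comments on the result}

Theorem \ref{main} shows that \eqref{DK} has a unique local solution for stable data. It then shows that
\[
\|f-F\|_{L^2}+\|V-V^0\|_{L^2}\le C(\epsilon+\delta^2)
\]
on every time interval on which $F$ is regular and stable. There is no smallness or analyticity assumption, no condition on the field lines, and no condition on $\delta/\epsilon$. In particular all the scalings $\delta=\epsilon^\alpha$, $\alpha>0$, of \cite{HK} are covered.

The theorem has restrictions. The data are compactly supported in $v$. They are also prepared, which means that they are gyrotropic up to a suitable correction of order $\epsilon$. Finally the ions must be Penrose stable. Our result therefore complements the cold ion theorem of \cite{HK} and does not contain it.

\subsubsection{Principle of the proof}

Everything rests on an $L^2$ estimate for the linearized system which is uniform over $1/\epsilon$ gyration periods. The method of \cite{HKR} is to invert the dielectric function. This is impossible here, because in a magnetic field that function vanishes on the imaginary axis, at the frequencies of the Bernstein waves \cite{Ber,BW}. The classical energy argument, due to Newcomb (see \cite{Ber}), needs an isotropic distribution, and \eqref{DK} does not preserve isotropy.

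We use each method where the other fails. Write $\nabla_vF=-\Psi^2(v-ab)$. The energy identity in a frame moving along the field at speed $u$ has one uncontrolled term of leading order. It involves only $(a-u)\partial_\parallel U$, where $U$ is the perturbation of the potential. Consider a wave with frequency $\omega$ and parallel wave number $k_\parallel$.
\begin{itemize}
\item If its parallel phase velocity is far from the range of $a$, we cancel the bad term by inserting the weight $(\omega+uk_\parallel)/(\omega+ak_\parallel)$ in the energy. This handles the undamped waves. The weight is suggested by the free energy of Morrison and Pfirsch \cite{MP}.
\item Otherwise we invert the dielectric function and gain half a derivative along the field. This step adapts the averaging estimate of \cite{HKR}.
\end{itemize}
To deal with the geometry, we divide the equation by $\Omega$. The singular term becomes a fixed rotation, which commutes with the operators we use. The price is that time derivatives must be estimated together with the others, as in \cite{Kr,Sc}.

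\subsection{Outline of the paper}

Section \ref{sec2} introduces the stability conditions and the initial data. In Section \ref{sec3} we state the linear stability inequality and the main theorem, and deduce the second from the first. The inequality is proved in Section \ref{sec4}. The Annex contains the scaling and the facts of symbolic calculus that we use.

\section{Stable profiles and prepared initial data}\label{sec2}

\subsection{The stability conditions}

Fix $x$, hence $b$. Consider a triple $(n,\Psi,a)$, where $n>0$ and $\Psi,a$ are gyrotropic functions of $v$. Assume that $\Psi=0$ and $a$ is constant for large $|v|$. Set
\[
n_1=\int\Psi^2dv,\quad q=\sqrt{1+\frac{n_1}n},\quad \bar u=\frac{\max a+\min a}2,\quad A=\frac{\max a-\min a}2,\quad r=(1+q)A .
\]
For $\Re p>0$ and $k\in\R^3$, the unmagnetized and magnetized dielectric functions are
\begin{align*}
\mathcal P(p,k)&=n+\int_0^\infty\!\!\int\Psi^2\,ik\cdot(v-ab)\,e^{-\theta(p+ik\cdot v)}\,dv\,d\theta,\\
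\mathcal D(p,k)&=n+\int_0^\infty\!\!\int\Psi^2\,ik\cdot(v-ab)\,\mathsf e\,dv\,d\theta,\qquad \mathsf e=\exp\Big(-p\theta-ik\cdot\int_0^\theta v_{\theta'}\,d\theta'\Big).
\end{align*}

\begin{defi}
The triple is \emph{$c_0$-stable} if, for all $\Re p>0$ and $k\in\R^3$,
\begin{align}
&\operatorname{dist}(\mathcal P(p,k),\R_-)\ge c_0,\tag{P}\label{P}\\
&\operatorname{dist}(\mathcal D(p,k),\R_-)\ge c_0\quad\text{whenever}\quad|\Im p+\bar uk_\parallel|\le r|k_\parallel| .\tag{H}\label{H}
\end{align}
\end{defi}

Condition \eqref{P} is the Penrose condition of \cite{HKR}. Condition \eqref{H} concerns only the waves whose parallel phase velocity lies in the \emph{window} $[\bar u-r,\bar u+r]$.

\begin{lem}\label{open}
We have
\begin{equation}\label{D2}
\mathcal D=n+n_1-\int_0^\infty\!\!\int\Psi^2\,(p+iak_\parallel)\,\mathsf e\,dv\,d\theta .
\end{equation}
If $a$ is constant, \eqref{H} holds with $c_0=n$.

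Suppose next that $n$, $1/n$, the $C^3$ norms of $\Psi,a$ and the support of $\Psi$ are bounded. Then there is $\varsigma>0$ with the following property. Every triple close enough in $C^3$ to a $c_0$-stable one satisfies \eqref{P} and \eqref{H} with constant $c_0/2$, and with $r$ replaced by $r+5\varsigma$. Moreover $\mathcal P$ is bounded, and $\mathcal D$ is bounded in this larger window.
\end{lem}

\begin{proof}
Formula \eqref{D2} follows from $ik\cdot v\,\mathsf e=\Theta\mathsf e-\partial_\theta\mathsf e-p\mathsf e$. If $a$ is constant, then $r=0$, so $p+iak_\parallel=\Re p$ in the window. The integral in \eqref{D2} has modulus at most $n_1$, and $\Re\mathcal D\ge n$.

In general, integrate by parts three times in $v_\parallel$. The inner integral in \eqref{D2} is bounded by $C(|p|+|k_\parallel|)e^{-\theta\Re p}(1+\theta|k_\parallel|)^{-3}$. Hence, for $|\Im p|\le C|k_\parallel|$, the function $\mathcal D$ is bounded and Lipschitz with respect to the triple, and $|k_\parallel\partial_p\mathcal D|\le C$. For $\mathcal P$, integrate by parts in the direction of $k$.
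\end{proof}

To control the distribution near the edge of its support, we write it as a function of a transported quantity. Fix $\beta\in C^\infty(\R)$ vanishing on $[0,\infty)$, and set
\[
f=\Gamma(K),\qquad \Gamma(s)=\int_s^\infty\beta^2,\qquad \T K=0 .
\]
All the functions $K$ below are equal to $2$ for large $|v|$. A \emph{solution of} \eqref{DK} will mean a gyrotropic $K^0$ such that $de^{V^0}=\int\Gamma(K^0)\,dv>0$ and $\Pi\T_{V^0}K^0=0$.

\begin{defi}\label{stable}
A gyrotropic function $K$ of $(x,v)$, or of $(t,x,v)$ with $t\in[0,T]$, is \emph{stable} if $n=\int\Gamma(K)\,dv>0$ and the following holds. There are gyrotropic functions $\lambda>0$ and $a$, independent of $v$ for large $|v|$, such that
\begin{equation}\label{mono}
\nabla_vK=\lambda\,(v-ab)\quad\text{in a neighbourhood of }\{K\le0\},
\end{equation}
and the triples $(n,\beta(K)\sqrt\lambda,a)$ are all $c_0$-stable for some $c_0>0$. If $K$ is of class $C^l$, we require $\lambda,a\in C^{l-2}$.
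\end{defi}

With $\Psi=\beta(K)\sqrt\lambda$, we have $\nabla_v\Gamma(K)=-\Psi^2(v-ab)$. Condition \eqref{mono} says that the distribution decreases with $|v_\perp|$. The point $ab$ is the centre of the sphere tangent to its level set, a notion familiar from quasilinear theory \cite{KE}. Conditions \eqref{mono} and \eqref{H} rule out the loss-cone and anisotropy instabilities of \cite{DGH,Har}.

\begin{rque}[Examples]
Let $M$ be a local Maxwellian with arbitrary smooth density $n_0(x)>0$, temperature $T_i(x)>0$ and velocity $u_0(x)b$. Its Penrose function is
\[
n_0+\frac{n_0}{T_i}\,\mathcal G\Big(\frac{p+iu_0k_\parallel}{\sqrt{T_i}\,|k|}\Big),\qquad \mathcal G(z)=\int_0^\infty\theta\,e^{-z\theta-\theta^2/2}d\theta .
\]
As is classical, $\mathcal G$ vanishes at infinity and takes no negative value for $\Re z\ge0$. So \eqref{P} holds.

Now take $\Gamma=\varkappa\Gamma_1$, where $\Gamma_1(s)=e^{-s}$ for $s\le-1$. Take $K_0=\log(\varkappa/M)$ where this is at most $1$, and $K_0\ge1$ elsewhere. Then $\Gamma(K_0)=M$ on $\{M\ge e\varkappa\}$, and $\Gamma(K_0)\to M$ in $W^{4,1}_v$ as $\varkappa\to0$, uniformly in $x$. Hence \eqref{P} holds for small $\varkappa$. Since $a=u_0(x)$, so does \eqref{H}. Thus truncated local Maxwellians are stable. By Lemma \ref{open}, so are their small anisotropic perturbations.
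\end{rque}

\subsection{Local solutions and prepared data}

Suppose that $\rho=\int f\,dv$ is bounded below by a positive constant. Apply the maximum principle to the Poisson equation and to its derivatives. This bounds $V$ in $C^l$ in terms of the $C^l$ norm of $\rho$, uniformly in $\delta$, including derivatives with respect to $t$ or to other parameters. It also gives $V-\log(\rho/d)=O(\delta^2)$ in $C^{l-2}$.

If $n$ is Lipschitz and bounded below, then $(n-\delta^2\Delta)^{-1}$ is bounded on $L^2$, $H^1$ and $L^\infty$, and $\delta\nabla(n-\delta^2\Delta)^{-1}$ is bounded on $L^2$, uniformly in $\delta$.

For fixed $\epsilon,\delta>0$ and smooth data, the usual iteration scheme gives a unique smooth solution of \eqref{S}. It can be continued as long as $V$ stays bounded in $C^2_x$.

\begin{defi}
A family of smooth data $K_0^{\epsilon,\delta}$ is \emph{prepared at order $m$} around $K_0$ if there is $C_0$ such that $K_0^{\epsilon,\delta}=2$ for $|v|\ge C_0$ and the corresponding solutions satisfy
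\[
\|K_0^{\epsilon,\delta}-K_0\|_{C^{m+1}}\le C_0\,\epsilon,\qquad \max_{|I|\le m+1}\big\|\partial^I_{t,x,v}K|_{t=0}\big\|_{L^\infty}\le C_0 .
\]
\end{defi}

This is Kreiss' bounded derivative condition \cite{Kr}. It puts no restriction on the limit $K_0$.

\begin{lem}\label{prep}
Every smooth gyrotropic $K_0$ with $\int\Gamma(K_0)\,dv>0$ admits, for small $\epsilon$, data prepared at any given order.
\end{lem}

\begin{proof}
Write the system as $\partial_tK+\epsilon^{-1}\Omega\Theta K=\mathcal N(K)$. We look for a formal solution $\sum\epsilon^it^jK_{ij}$ with $K_{00}=K_0$, $\Theta K_{0j}=0$, and $\Pi K_{i0}=0$ for $i\ge1$. The equations are
\[
(j+1)K_{i,j+1}+\Omega\Theta K_{i+1,j}=\mathcal N_{ij},
\]
where $\mathcal N_{ij}$ involves only coefficients of total degree at most $i+j$. For fixed $i+j$, and for $i=0,1,\dots$ in turn, the gyroaverage of this equation determines $\Pi K_{i,j+1}$, and the remaining part determines $(1-\Pi)K_{i+1,j}$. The coefficients are smooth uniformly in $\delta$. Apart from $K_{00}$, they are compactly supported in $v$.

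Let $\hat K$ be the truncation at total degree $m+1$, and take $K_0^{\epsilon,\delta}=\hat K|_{t=0}$. The residual of $\hat K$ vanishes to order $m+1$ at $(t,\epsilon)=0$. Induction on $j\le m+1$ gives $\partial_t^j(K-\hat K)|_{t=0}=O(\epsilon^{m+2-j})$ in every $C^l$.
\end{proof}

\section{From (S) to the drift-kinetic equation}\label{sec3}

\subsection{The stability inequality and the main theorem}

The linearization of \eqref{S} will take the form
\begin{equation}\tag{L}\label{L}
\T w=\big(\Psi(v-ab)+\epsilon\ee\big)\cdot\nabla_xU+G,\qquad (n-\delta^2\Delta)U=-\int\Psi w\,dv .
\end{equation}
On a time interval $[0,t_1]$, we write $\|g\|_\gamma$ for the $L^2$ norm of $e^{-\gamma t}g$ in all its variables.

\begin{prop}[Stability inequality]\label{lin}
There is an integer $s_0$ with the following property. Let $L,c_0>0$ and $t_1\le L$. Assume that on $[0,t_1]$:
\begin{itemize}
\item $V,n$ (functions of $t,x$) and $\Psi,a,\ee$ (functions of $t,x,v$) are bounded by $L$ in $C^{s_0}$, and $n\ge1/L$;
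\item $\Psi$, $\ee$ and $\nabla_va$ vanish for $|v|\ge L$;
\item $\Theta a=0$, $\|\Theta\Psi\|_{C^{s_0}}\le L\epsilon$, and $(n,\Pi\Psi,a)$ is $c_0$-stable at each $(t,x)$.
\end{itemize}
Then there are $\epsilon_0,\gamma_0,C$, depending only on $L,c_0,B$, such that for $\epsilon\le\epsilon_0$, $\delta\le1$ and $\gamma\ge\gamma_0$, every $C^1$ solution $w$ of \eqref{L} supported in $|v|\le L$ satisfies
\[
\sqrt\gamma\,\|w\|_\gamma\le C\big(\|G\|_\gamma+\|w(0)\|_{H^1}+\epsilon^{-1}\|\Theta w(0)\|_{L^2}\big).
\]
\end{prop}

In the next statement, all function spaces refer to $(t,x,v)$ or to $(t,x)$.

\begin{thm}\label{main}
There is an integer $m_0$ such that the following holds for $m\ge m_0$. Let $K_0(x,v)$ be smooth and stable.
\begin{enumerate}
\item[(i)] For some $T>0$, equation \eqref{DK} has a unique solution $K^0$ of class $C^{m-6}$ on $[0,T]$ with $K^0(0)=K_0$. This solution is stable.
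\item[(ii)] Let $[0,T]$ be any interval on which such a stable solution exists, and set $F=\Gamma(K^0)$. Let $K_0^{\epsilon,\delta}$ be prepared at order $m$ around $K_0$. There are $\epsilon_0,C>0$ such that, for all $\epsilon,\delta\in(0,\epsilon_0]$, the solution of \eqref{S} with initial datum $\Gamma(K_0^{\epsilon,\delta})$ is smooth on $[0,T]$ and satisfies
\begin{gather*}
\|f\|_{H^{m-1}}+\|V\|_{H^m}\le C,\\
\|f-F\|_{L^2}+\|V-V^0\|_{L^2}\le C(\epsilon+\delta^2).
\end{gather*}
In particular $(f,V)\to(F,V^0)$ in $C^{m-6}$ as $(\epsilon,\delta)\to(0,0)$.
\end{enumerate}
\end{thm}

\subsection{Convergence proof}

Take $m_0=\max(2s_0,40)$ and $s=\lfloor m/2\rfloor+3$. We write $\beta$ for $\beta(K)$, so that $\T\beta=0$, and we set $n=de^V$.

\medskip\noindent\textbf{Step 1: linearization.}
Let $K^*$ be stable and of class $C^{m-6}$ on $[0,T]$, with associated functions $\lambda^*,a^*$. Suppose that the solution satisfies, on $[0,t_1]\subset[0,T]$,
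\begin{equation}\label{boot}
\|K\|_{C^s}\le L_1,\qquad \sup_t\|K-K^*\|_{C^5_{x,v}}\le\eta ,
\end{equation}
where $\eta$ is small in terms of $K^*$ and $L_1$. Then $\rho$ is bounded below, $V$ is bounded in $C^s$, and $K-2$ has bounded support in $v$. The equation $\Theta K=-\epsilon\Omega^{-1}\T_VK$ gives
\begin{equation}\label{gyro}
\|\Theta K\|_{C^{s-1}}+\|(1-\Pi)K\|_{C^{s-1}}\le C\epsilon .
\end{equation}

Any gyrotropic $g$ satisfies $\nabla_vg=\lambda_gv-a_gb$, with
\[
\lambda_g=\int_0^1\tau\,(\Delta_{v_\perp}g)(v_\parallel b+\tau v_\perp)\,d\tau,\qquad a_g=\lambda_gv_\parallel-b\cdot\nabla_vg .
\]
Take $g=\Pi K-K^*$, and set $\lambda=\lambda^*+\lambda_g$ and $a=(\lambda^*a^*+a_g)/\lambda$. For small $\eta$ we have $\nabla_v\Pi K=\lambda(v-ab)$ near $\{K\le0\}$. Therefore
\[
\frac\beta{\sqrt\lambda}\nabla_vK=\Psi(v-ab)+\epsilon\ee,\qquad \Psi=\beta\sqrt\lambda,\qquad \ee=\frac\beta{\epsilon\sqrt\lambda}\nabla_v(1-\Pi)K .
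\]
By \eqref{gyro} and Lemma \ref{open}, the assumptions of Proposition \ref{lin} hold when $\eta,\epsilon,\delta$ are small.

Now let $\tilde K,\tilde V$ solve
\begin{equation}\label{pert}
\T\tilde K=\nabla\tilde V\cdot\nabla_vK+G,\qquad (n-\delta^2\Delta)\tilde V=-\int\beta^2\tilde K\,dv+H .
\end{equation}
Apply the proposition to $w=\beta\tilde K/\sqrt\lambda$ and $U=\tilde V-(n-\delta^2\Delta)^{-1}H$. Since $\lambda$ is gyrotropic, $\T\lambda$ is bounded, and the term it produces is absorbed for large $\gamma$. We obtain
\begin{equation}\label{lin2}
\sqrt\gamma\|\beta\tilde K\|_\gamma\le C\big(\|\beta G\|_\gamma+\|H\|_\gamma+\|\nabla_xH\|_\gamma+\|\tilde K(0)\|_{H^1}+\epsilon^{-1}\|\Theta\tilde K(0)\|_{L^2}\big).
\end{equation}

\medskip\noindent\textbf{Step 2: uniform bounds under \eqref{boot}.}
With derivatives in $(t,x,v)$, define
\[
\mathcal H=\sum_{|I|=m}\|\beta\,\partial^IK\|_\gamma+\sum_{|I|\le m-1}\|\partial^I(K-2)\|_\gamma .
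\]
In each product below, at most one factor carries more than $s$ derivatives, and the others are bounded. Differentiating the Poisson equation gives, by induction on the order,
\[
\sum_{|I|\le m}\|\partial^IV\|_\gamma\le C(1+\mathcal H).
\]

Introduce the vector fields
\[
Z_0=\partial_t,\qquad Z_i=\partial_{x_i}+\big((b\wedge\partial_{x_i}b)\wedge v\big)\cdot\nabla_v\quad(i=1,2,3).
\]
They commute with $\Theta$, because $(b\wedge\partial_{x_i}b)\wedge b=\partial_{x_i}b$. They also satisfy $\int Z^Ig\,dv=\partial^I_{t,x}\int g\,dv$. Apply $\nabla_v^lZ^I$, with $1\le l+|I|\le m$, to the equation $\epsilon^{-1}\Theta K+\Omega^{-1}\T_VK=0$. We get
\[
\T\nabla_v^lZ^IK=\epsilon^{-1}\mathsf A_l(x)\nabla_v^lZ^IK+\mathbf 1_{l=0}\,\nabla\partial^IV\cdot\nabla_vK+G_{l,I}.
\]
Here $\mathsf A_l$ is a skew-symmetric matrix and $\mathsf A_0=0$. The term $G_{l,I}$ has bounded support in $v$, and is bounded pointwise by the derivatives of $K$ and $V$ of orders $1$ to $l+|I|$.

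If $l+|I|\le m-1$, the $L^2$ estimate for $\T$ gives $\sqrt\gamma\|\nabla_v^lZ^I(K-2)\|_\gamma\le C(1+\mathcal H)$. If $l+|I|=m$ and $l\ge1$, it gives the same bound with the weight $\beta$.

If $l=0$ and $|I|=m$, then $\tilde K=Z^IK$ and $\tilde V=\partial^IV$ solve \eqref{pert}, with $H$ involving at most $m-1$ derivatives of $K$ and $V$. In $\nabla_xH$, each derivative of $K$ of order $m$ comes with the factor $\Gamma''(K)=-2\beta(K)\beta'(K)$. Hence $\|H\|_\gamma+\|\nabla_xH\|_\gamma\le C(1+\mathcal H)$. The initial terms in \eqref{lin2} are bounded, since $\epsilon^{-1}\Theta Z^IK=-Z^I(\Omega^{-1}\T_VK)$ and the data are prepared.

Altogether $\sqrt\gamma\,\mathcal H\le C(1+\mathcal H)$. Fixing $\gamma$ large, we conclude that
\begin{equation}\label{unif}
\|K-2\|_{H^{m-1}}+\|V\|_{H^m}\le C\quad\text{on }[0,t_1],
\end{equation}
with $C$ independent of $\epsilon,\delta,t_1$. Since $s+5\le m-1$ and $H^4_{x,v}\subset L^\infty$, this implies
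\begin{equation}\label{holder}
\|\partial^IK(t)-\partial^IK(0)\|_{L^\infty}\le C\sqrt t\qquad\text{for }|I|\le s .
\end{equation}

\medskip\noindent\textbf{Step 3: comparison with the limit.}
We keep assumption \eqref{boot}, with $t_1$ bounded below. By \eqref{unif}, $K$ and $V$ are bounded in $C^{m-5}$. Let $K^0$ be any $C^{m-6}$ solution of \eqref{DK} on $[0,t_1]$ with datum $K_0$. Define $K^1$ by $\Omega\Theta K^1=-\T_{V^0}K^0$ and $\Pi K^1=0$. Set
\[
\tilde K=K-K^0-\epsilon K^1,\quad \tilde V=V-V^0,\quad \epsilon_1=\epsilon+\delta^2,\quad \mathcal X(t)=\|\tilde V\|_{L^2([0,t]\times\mathbb T^3)} .
\]
Then \eqref{pert} holds with
\[
G=-\nabla\tilde V\cdot\nabla_v\tilde K-\epsilon\T_{V^0}K^1,\qquad \|H\|_{C^1_x}\le C\big(\epsilon_1+\|\tilde K\|_{C^1_{x,v}}^2+\|\tilde V\|_{C^1_x}^2\big).
\]
At $t=0$ we have $\tilde K=O(\epsilon)$ and $\tilde V=O(\epsilon_1)$ in $C^1$. Moreover
\[
\epsilon^{-1}\Omega\Theta\tilde K=-(1-\Pi)\big(\T_VK-\T_{V^0}K^0\big)
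\]
is $O(\epsilon_1)$ at $t=0$, the time derivative being controlled by \eqref{gyro}.

By interpolation, $\|\nabla\tilde V\|_{L^\infty_x}\le C\|\tilde V\|_{L^2_x}^{9/10}$. The transport equation and the maximum principle for the Poisson equation then give $|\tilde K|+|\tilde V|\le C(\epsilon_1+\mathcal X^{9/10})$. Interpolating again,
\[
\|\tilde K\|_{C^1_{x,v}}+\|\tilde V\|_{C^1_x}\le C(\epsilon_1+\mathcal X)^{3/4}.
\]
Now \eqref{lin2} on $[0,t]$, with $\gamma$ fixed, and the second equation of \eqref{pert} yield
\[
\|\beta\tilde K\|_{L^2([0,t]\times\mathbb T^3\times\R^3)}+\mathcal X(t)\le C\big(\epsilon_1+\mathcal X(t)^{3/2}\big).
\]
The function $\mathcal X$ is continuous and $\mathcal X(0)=0$. Hence $\mathcal X\le C\epsilon_1$ for small $\epsilon_1$. Expanding $\Gamma$, we obtain on $[0,t_1]$
\begin{equation}\label{rate}
\|f-F\|_{L^2}+\|V-V^0\|_{L^2}\le C\epsilon_1,\qquad \|K-K^0\|_{L^\infty}\le C\epsilon_1^{3/4}.
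\end{equation}

\medskip\noindent\textbf{Step 4: conclusion.}
First take $K^*=K_0$ and $L_1=C_0+1$. By \eqref{holder}, the bounds \eqref{boot} persist up to a time independent of $\epsilon$ and $\delta$. By \eqref{unif}, a subsequence converges in $C^{m-6}$. Its limit $K^0$ solves \eqref{DK}, by \eqref{gyro} and because $\Pi\T_VK=0$. The construction of Step 1, applied to $K^0$, shows that it is stable. By \eqref{rate}, any solution with the same datum is the limit of the same family, which gives uniqueness. Together with Lemma \ref{prep}, this proves (i).

For (ii), take $K^*=K^0$ and $L_1=\|K^0\|_{C^s}+1$. By the above, \eqref{boot} holds on a fixed initial interval for small $\epsilon,\delta$. On any longer interval where it holds, \eqref{unif}, \eqref{rate} and interpolation show that $\|K-K^0\|_{C^s}\to0$, uniformly in $t_1$. So \eqref{boot} holds on $[0,T]$ for small $\epsilon,\delta$, and (ii) follows. \qed

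\section{Proof of the stability inequality}\label{sec4}

Only finitely many derivatives of the coefficients are used in this section. Their number determines $s_0$, and ``smooth'' is meant in this sense. Constants are independent of $\epsilon$, $\delta$ and $\gamma\ge1$.

\subsection{Reduction and localization}

We first subtract $w(0)$ from $w$. This adds to $G$ a term bounded by $C(\|w(0)\|_{H^1}+\epsilon^{-1}\|\Theta w(0)\|_{L^2})$. So we may assume $w(0)=0$.

Next we extend the coefficients to $t\in\R$. Beyond each endpoint we use the Taylor polynomial in $t$, and cut off its nonconstant terms at a small fixed distance. For $V$ we cut off the constant term too. By Lemma \ref{open}, the assumptions persist with new values of $L,c_0$ and half as many derivatives. We extend $G$ by zero, and $w$ by solving \eqref{L}, with $w=0$ for $t\le0$. The velocity support of $w$ remains bounded.

It now suffices to prove $\sqrt\gamma\|w\|_\gamma\le C\|G\|_\gamma$ on $\R$ \emph{when the left side is finite}. Indeed, for fixed $\epsilon,\delta$ it is finite for very large $\gamma$. If it is finite for $\gamma+1$, apply the estimate to $w/(1+\tau e^t)$, absorb the extra source term, and let $\tau\to0$. This shows that it is finite for $\gamma$.

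From now on $w,U,G$ denote the products of these functions with $e^{-\gamma t}$. The norm $\|\cdot\|$ and the product $\langle\cdot,\cdot\rangle$ are those of $L^2(dt\,dx\,dv)$ or $L^2(dt\,dx)$. Set
\[
h=\Psi U-w,\qquad n_1=\int\Psi^2dv,\qquad P=n+n_1-\delta^2\Delta .
\]
This $n_1$ differs by $O(\epsilon)$ from the one attached to $\Pi\Psi$, and we use it in $q$ and $r$. System \eqref{L} becomes
\begin{equation}\label{heq}
(\gamma+\T)h=\Psi(\gamma+\partial_t+a\partial_\parallel)U-\epsilon\ee\cdot\nabla U+G_1,\qquad PU=\int\Psi h\,dv,
\end{equation}
where $G_1=U\T\Psi-G$ and $\T\Psi$ is bounded. We have $\|U\|+\delta\|\nabla U\|+\|h\|\le C\|w\|$.

For fixed $\epsilon,\delta$, the equations give $U\in L^2_tH^2_x$, $\partial_tU\in L^2_tH^1_x$ and $\T h\in L^2$. With Friedrichs' lemma, this justifies the integrations by parts below.

We cover $\R\times\mathbb T^3$ by small boxes $\Oo_j'\Subset\Oo_j$, of fixed size and bounded overlap. In each box we use Clebsch coordinates $X=(t,S,z)$, $S=(S_1,S_2)$, in which
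\[
B=\nabla S_1\wedge\nabla S_2,\qquad \partial_\parallel=\partial_z,\qquad dS\,dz=\Omega\,dx .
\]
We denote by $\xi$ the components of $v$ in a direct orthonormal frame $(e_1,e_2,b)$. Then $\Theta$ generates rotations of $\xi$ about a fixed axis, and $\Omega^{-1}\T-\epsilon^{-1}\Theta$ is smooth uniformly in $\epsilon$.

Let $\varrho=(\nabla S_i\cdot(b\wedge v)/\Omega)_{i=1,2}$. Since $\Omega\Theta\varrho=v\cdot\nabla S$, the guiding centre $S-\epsilon\varrho$ satisfies
\begin{equation}\label{gc}
\T(S-\epsilon\varrho)=-\epsilon\,\T_V\varrho .
\end{equation}

The dual variables of $X$ are $\kk=(\omega,\tilde k)$, with $\tilde k=(k_S,k_z)$. The physical wave vector is $k=k_S\cdot\nabla S+k_z\nabla z$, so that $k_\parallel=k_z$.

Take $\varsigma$ from Lemma \ref{open}, and $c_1>0$ such that $qA/(qA+\varsigma)\le1-3c_1$ everywhere. Let $u_j,r_j$ be the values of $\bar u,r$ at some point of $\Oo_j$. The functions $\bar u,A,q$ are Lipschitz in $(t,x)$, and $r-A=qA$. We can therefore choose a smooth $u(t,x)$ so close to $\bar u$, and the boxes so small, that on $\Oo_j$
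\begin{equation}\label{boxes}
|\bar u-u_j|+|r-r_j|\le\varsigma,\qquad 0\le\frac{\sup|a-u|}{r_j+\varsigma-\sup|a-u_j|}\cdot\frac{\sup\Omega}{\inf\Omega}\cdot\sup q\le1-2c_1 ,
\end{equation}
with a denominator at least $\varsigma/2$. Finally, $\E_j$ denotes the sum of the $L^2$ norms of $w$, $U$ and $G$ over $\Oo_j$.

\subsection{Smoothing of velocity averages}

For small $\kappa>0$, the \emph{slow region} is
\[
\Z_s=\big\{|\omega+u_jk_z|\le(r_j+2\varsigma)|k_z|,\quad \epsilon|k_S|\le\kappa|k_z|,\quad |k_z|\ge\kappa^{-2}\big\}.
\]

\begin{lem}\label{smooth}
There is $\kappa>0$ such that the following holds for small $\epsilon$. Let $\zeta(X)$ and $\psi(X,v)$ be smooth and supported over $\Oo_j'$. Then $g=\zeta U$ and $g=\int\psi h\,dv$ both satisfy
\[
\big\|(1+\epsilon|\tilde k|)^{1/2}\hat g\big\|_{L^2(\R^4)}+\big\||k_z|^{1/2}\hat g\big\|_{L^2(\Z_s)}\le C\E_j .
\]
The constant is controlled linearly by finitely many derivatives of $\zeta$ or $\psi$.
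\end{lem}

\begin{proof}
We may assume that $\psi$ has bounded support in $v$. We prove the two bounds together, writing the system in two ways as
\begin{equation}\label{common}
(\gamma+\T)g_*=\mathsf QU+G_*,\qquad (n_*-\delta^2\Delta)U=\int\Psi g_*\,dv .
\end{equation}
The table gives these two forms, along with a time factor $\nu$, a time scale $\ell$, a weight $\Lambda$, a frozen velocity $\bar v$ and a frequency region $\Z$.
\[
\begin{array}{c|c|c}
&\text{Case 1}&\text{Case 2}\\\hline
g_*,\ n_*,\ G_*&-w,\ n,\ -G&h,\ n+n_1,\ G_1\\
\mathsf Q&-(\Psi(v-ab)+\epsilon\ee)\cdot\nabla&\Psi(\gamma+\partial_t+a\partial_z)-\epsilon\ee\cdot\nabla\\
\nu,\ \ell,\ \Lambda&1,\ \epsilon,\ \langle\tilde k\rangle&1/\Omega,\ 1,\ \langle k_z\rangle\\
\bar v(\sigma)&v&v_{\sigma/\epsilon}\\
\Z&\{\epsilon|\tilde k|\ge\kappa^{-2}\}&\Z_s
\end{array}
\]
Since $h=\Psi U-w$, it is enough to prove
\begin{equation}\label{goal}
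\sqrt\ell\,\|\Lambda^{1/2}\hat g\|_{L^2(\Z)}\le C\E_j\qquad\text{for }g=\zeta U\text{ and }g=\textstyle\int\psi g_*\,dv .
\end{equation}

Let $\Z^+$ be defined like $\Z$, with $2\kappa$ in place of $\kappa$ and $4\varsigma$ in place of $2\varsigma$. Choose cutoffs $\chi(\kk),\chi_1(\kk)$ supported in $\Z^+$, with gradients in the class $S(\Lambda^{-1})$ of the Annex, such that $\chi=1$ on $\Z$ and $\chi_1=1$ near $\operatorname{supp}\chi$. On $\Z^+$, the symbol of $\mathsf Q$ is $O(\gamma+\Lambda)$.

\medskip\noindent\textbf{Step 1: characteristics.}
Let $\phi_\sigma(X,\xi)=(X_\sigma,\xi_\sigma)$ be the flow of $\nu\T$, for $|\sigma|\le\kappa\ell$. In this step each $O(\cdot)$ also bounds the derivatives in $(X,\xi)$. Define
\[
\Phi=\kk\cdot(X_\sigma-X),\qquad \Phi_0=\nu(x)\Big(\omega\sigma+k\cdot\int_0^\sigma\bar v(\sigma')\,d\sigma'\Big).
\]
In Case 1 we have $t_\sigma=t+\sigma$, $\xi_\sigma=\xi+O(\sigma/\epsilon)$ and $\Phi-\Phi_0=O(\sigma^2|\tilde k|/\epsilon)$.

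In Case 2, rotate $\xi$ back by the angle $\sigma/\epsilon$. The resulting differential equation has a right side that is uniformly smooth in $(X,\xi)$. Hence $X_\sigma=X+O(\sigma)$, and $\xi_\sigma$ agrees with the components of $\bar v(\sigma)$ up to $O(\sigma)$. It follows that the displacements in $t$ and $z$ agree with those in $\Phi_0$ up to $O(\sigma^2)$. By \eqref{gc},
\[
S_\sigma-S=\epsilon\big(\varrho(x,v_{\sigma/\epsilon})-\varrho(x,v)\big)+O(\epsilon\sigma),
\]
and the first term on the right is the displacement in $\Phi_0$.

Thus, in both cases,
\begin{equation}\label{phase}
\Phi-\Phi_0=O(\kappa|\sigma|\Lambda)\quad\text{on }\Z^+ .
\end{equation}

Put $M=|\sigma||\tilde k|$ in Case 1, and $M=|\sigma k_z|+\epsilon|k_S||\sin(\sigma/2\epsilon)|$ in Case 2. The phase $\Phi_0$ is affine in $\xi$. It satisfies $|\nabla_\xi\Phi_0|\ge cM$, and its derivatives of positive order in $(X,\xi)$ are $O(M)$. Since $M\ge c|\sigma|\Lambda$, the same bounds hold for small $\kappa$ for $\Phi$, and for every convex combination of $\Phi$ and $\Phi_0$.

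Let $\mathfrak a(X,\xi)$ be a smooth amplitude with bounded support in $\xi$. Integration by parts in $\xi$ gives, on $\Z^+$ and for any given $N$,
\begin{equation}\label{osc}
\Big|\partial_X^I\partial_\kk^J\int\mathfrak a\,e^{i\Phi}d\xi\Big|\le C|\sigma|^{|J|}(1+|\sigma|\Lambda)^{-N}.
\end{equation}

\medskip\noindent\textbf{Step 2: duality.}
Let $\vartheta(\sigma)=\vartheta_0(\sigma/\kappa\ell)$, where $\vartheta_0$ is smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For a test function $\varphi(X)$, put
\[
\mathsf W_\psi\varphi=\int_0^\infty\vartheta(\sigma)\,e^{-\gamma(t_\sigma-t)}\big(\nu\psi\,\chi_1(D)\varphi\big)\circ\phi_\sigma\,d\sigma,\qquad \mathsf K_\psi\varphi=\int\mathsf Q^*\mathsf W_\psi\varphi\,dv .
\]
Define $\mathsf W'_\psi$ in the same way, with $\vartheta'$ in place of $\vartheta$. For small $\kappa$, these functions are supported over $\Oo_j$. We have
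\[
(\gamma-\T)\mathsf W_\psi\varphi=\psi\chi_1(D)\varphi+\nu^{-1}\mathsf W'_\psi\varphi .
\]
Pairing with $g_*$ and using \eqref{common} gives
\begin{equation}\label{dual}
\Big\langle\int\psi g_*\,dv,\chi_1(D)\varphi\Big\rangle=\langle U,\mathsf K_\psi\varphi\rangle+\langle G_*,\mathsf W_\psi\varphi\rangle-\langle g_*,\nu^{-1}\mathsf W'_\psi\varphi\rangle .
\end{equation}

The factor $e^{-\gamma(t_\sigma-t)}$ and its derivatives in $(X,\xi)$ are $O(e^{-c\gamma\sigma})$. For $N$ large,
\[
\int_0^\infty\sigma^le^{-c\gamma\sigma}(1+\sigma\Lambda)^{-N}d\sigma\le C(\gamma+\Lambda)^{-1-l}.
\]
So by \eqref{osc}, the symbol $e^{-i\kk\cdot X}\mathsf K_\psi e^{i\kk\cdot X}$ of $\mathsf K_\psi$ lies in $S(1)$, and its gradient in $\kk$ lies in $S(\Lambda^{-1})$.

Next expand $\|\mathsf W_\psi\varphi\|^2$ as a double integral in $(\sigma,\sigma')$, and change variables by $\phi_{\sigma'}$. This produces integrals of the form \eqref{osc} at time $\sigma-\sigma'$. Hence $\mathsf W_\psi^*\mathsf W_\psi\in\ell\Op S(\Lambda^{-1})$. In the same way ${\mathsf W'_\psi}^*\mathsf W'_\psi\in\ell^{-1}\Op S(\Lambda^{-1})$. The last two terms of \eqref{dual} are therefore bounded by
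\begin{equation}\label{err}
C_\kappa\,\ell^{-1/2}\,\E_j\,\|\Lambda(D)^{-1/2}\varphi\| .
\end{equation}

\medskip\noindent\textbf{Step 3: ellipticity.}
Choose $\Oo_j'\Subset\Oo''\Subset\Oo_j$, and a cutoff $\zeta_1$ supported in $\Oo_j$ and equal to $1$ near $\overline{\Oo''}$. Step 2 also applies to $\psi=\zeta_1\Psi$. By the field equation in \eqref{common}, $|\langle U,\mathsf D\varphi\rangle|$ is bounded by \eqref{err}, where
\[
\mathsf D=(n_*-\delta^2\Delta)\,\zeta_1\chi_1(D)-\mathsf K_{\zeta_1\Psi}.
\]
The symbol $\mathsf d$ of $\mathsf D$ lies in $S(\langle\delta\tilde k\rangle^2)$, and $\nabla_\kk\mathsf d\in S(\langle\delta\tilde k\rangle^2\Lambda^{-1})$.

We evaluate $\mathsf d$ on $\Oo''\times\{\chi_1=1\}$. In the symbol of $\mathsf K_{\zeta_1\Psi}$, we make two groups of replacements.
\begin{itemize}
\item We replace $\Phi$ by $\Phi_0$, $t_\sigma-t$ by $\nu\sigma$, $\nu\circ\phi_\sigma$ by $\nu$, and both $\Psi$ and $\Psi\circ\phi_\sigma$ by $\Pi\Psi$. We also drop the term $\epsilon\ee\cdot\nabla$. By \eqref{phase} and \eqref{osc}, the error is $O(\kappa+\epsilon)$.
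\item We let the derivatives in $\mathsf Q^*$ act only on $e^{i\kk\cdot X}$, and replace $\vartheta$ by $1$. The error is $O(1/(\kappa\ell\Lambda))=O(\kappa)$.
\end{itemize}
The constants here do not depend on $\kappa$. What remains is the complex conjugate of the integral in $\mathcal P$, or of the integral in \eqref{D2}. Thus
\[
\mathsf d=\overline{\mathcal D_*}+\delta^2|k|^2+O(\kappa+\epsilon)\langle\delta\tilde k\rangle^2,\qquad
\mathcal D_*=\begin{cases}\mathcal P(\gamma+i\omega,k)&\text{in Case 1},\\[1mm] \mathcal D\big(\frac\epsilon\Omega(\gamma+i\omega),\frac\epsilon\Omega k\big)&\text{in Case 2},\end{cases}
\]
for the triple $(n,\Pi\Psi,a)$ at the point $X$. By \eqref{boxes} and Lemma \ref{open}, $\mathcal D_*$ is bounded and stays away from $\R_-$. We fix $\kappa$ so small that $|\mathsf d|\ge c\langle\delta\tilde k\rangle^2$ on this set, for small $\epsilon$.

Let $\mathsf s\in S(\Lambda^{1/2})$ be supported in $\Oo''\times\operatorname{supp}\chi$. Then
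\[
\mathsf D\Op(\mathsf s/\mathsf d)-\Op(\mathsf s)\in\Op S(\Lambda^{-1/2}),
\]
and the range of this operator is supported in $\Oo_j$. Consequently
\[
|\langle U,\Op(\mathsf s)\varphi\rangle|\le C\ell^{-1/2}\E_j\|\varphi\| .
\]
The choice $\mathsf s=\Omega\zeta\chi\Lambda^{1/2}$ gives \eqref{goal} for $\zeta U$. The operator $\mathsf K_{\Omega\psi}(\chi\Lambda^{1/2})(D)$ is also of the form $\Op(\mathsf s)$. Hence \eqref{dual} gives \eqref{goal} for $\int\psi g_*\,dv$.
\end{proof}

\subsection{A multiplier for the fast waves}

Take a partition of unity $\sum\zeta_j^2=1$, with $\zeta_j$ supported in $\Oo_j'$. Set $(w_j,h_j,U_j)=\zeta_j(w,h,U)$.

\begin{lem}\label{fast}
For small $\epsilon$ there are operators $\mathsf N_j$, independent of $\gamma$, with the following properties.
\begin{enumerate}
\item[(a)] If $g,g'$ are supported in $\Oo_j'\times\{|v|\le L\}$, then $|\langle\mathsf N_jg,g'\rangle|\le(1-c_1)\|g\|\|g'\|/\sup_{\Oo_j}q$.
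\item[(b)] $|\langle\mathsf N_j\T h_j,h_j\rangle|+|\langle\mathsf N_j(\epsilon\ee\cdot\nabla U_j),h_j\rangle|\le C\E_j^2$.
\item[(c)] $\big|\big\langle\Psi(a-u)\partial_zU_j-\mathsf N_j\Psi(\partial_t+a\partial_z)U_j,\ h_j\big\rangle\big|\le C\E_j^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We measure transverse lengths in Larmor radii, and set
\[
y=S/\epsilon,\qquad Y=y-\varrho .
\]
Extend all coefficients smoothly outside the box, and cut off $\varrho$ for large $\xi$. For small $\epsilon$, the map $(t,y,z,\xi)\mapsto(t,Y,z,\xi)$ is a diffeomorphism of $\R^7$. Its derivatives and those of its inverse are uniformly bounded, and its Jacobian is $\mathsf j=1+O(\epsilon)$. By \eqref{gc}, in the variables $(t,Y,z,\xi)$ and on the support of $h_j$,
\begin{equation}\label{normal}
\Omega^{-1}\T=\epsilon^{-1}\Theta_0+\mathcal Y .
\end{equation}
Here $\Theta_0$ generates the rotations of $\xi$ at fixed $(t,Y,z)$, and $\mathcal Y$ is a vector field with uniformly bounded smooth coefficients.

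\medskip\noindent\textbf{Step 1: construction.}
Let $k'=(k_Y,k_\xi)$ be dual to $(Y,\xi)$. Choose an even function $\chi_f(\omega,k_z,|k'|)$ with values in $[0,1]$, homogeneous of degree $0$ and smooth away from the origin, such that
\begin{gather*}
\operatorname{supp}\chi_f\subset\big\{|\omega+u_jk_z|\ge(r_j+\varsigma)|k_z|,\ |k'|\le|\omega|+|k_z|\big\},\\
\chi_f=1\quad\text{near}\quad\big\{|\omega+u_jk_z|\ge(r_j+2\varsigma)|k_z|,\ k'=0\big\}.
\end{gather*}
Let $\tilde a,\tilde u$ be the functions $a,u$ evaluated at $(t,\epsilon Y,z,\xi)$. Consider the symbol
\[
\mathsf p=\chi_f\,\frac{(\tilde a-\tilde u)k_z}{\omega+\tilde ak_z}.
\]
We multiply it by a cutoff in $(t,\epsilon Y,z)$, supported in $\Oo_j$ and equal to $1$ near $\overline{\Oo_j'}$. We also multiply it by a radial cutoff that removes the frequencies below a large constant. By \eqref{boxes} the denominator is elliptic on the support, so this is a classical symbol of order $0$.

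Let $\mathsf M$ be the self-adjoint part of the corresponding operator, in the variables $(t,Y,z,\xi)$. It is real. Since $a$ is gyrotropic, it commutes exactly with $\Theta_0$. Define $\mathsf N_j=\Omega\,\mathsf j\,\mathsf M\,\Omega^{-1}$, so that
\[
\langle\mathsf N_jg,g'\rangle=\epsilon^2\int\mathsf M(g/\Omega)\,g'\,dt\,dY\,dz\,d\xi .
\]
The norm of $\mathsf M$ is at most $\sup|\mathsf p|+o(1)$ as the low frequency cutoff goes to infinity. Fixing that cutoff large enough, we deduce (a) from \eqref{boxes}.

In \eqref{normal}, the operator $\mathsf M\Theta_0$ is skew-symmetric, and $\mathsf M\mathcal Y+\mathcal Y^*\mathsf M$ has order $0$. This bounds the first term of (b).

\medskip\noindent\textbf{Step 2: action on potentials.}
In the variables $(t,y,z,\xi)$, $\mathsf N_j$ is a classical operator of order $0$, uniformly in $\epsilon$. We apply it to functions $\psi_1(\xi)U_j(t,y,z)$, where $\psi_1$ is a cutoff equal to $1$ for $|\xi|\le2L$.

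On such functions, an operator of order $l$ with symbol $\mathsf t$ acts as an operator in $(t,y,z)$ depending smoothly on $\xi$. Its symbol is
\[
(2\pi)^{-3}\int e^{i\xi\cdot k_\xi}\,\mathsf t\,\hat\psi_1(k_\xi)\,dk_\xi .
\]
By Taylor's formula, this equals $\psi_1\mathsf t|_{k_\xi=0}$ modulo symbols of order $l-1$.

Let $\mathsf R$ be any operator of order $0$ in $(t,y,z)$ depending smoothly on $\xi$. We claim that
\begin{equation}\label{rem}
|\langle\mathsf R\,\partial U_j,h_j\rangle|\le C\E_j^2\qquad\text{for }\partial\in\{\partial_{y_1},\partial_{y_2},\epsilon\partial_z\}.
\end{equation}
The commutators of $\mathsf R$ with these three derivatives have order $0$. By duality and interpolation, $\mathsf R$ is therefore bounded for the norms with Fourier weights $(1+\epsilon|\tilde k|)^{\pm1/2}$. Now cut off $\mathsf R$ in $\xi$ and expand it in a Fourier series on a cube containing the velocity support of $h$. Each term pairs $\partial U_j$ with a velocity average of $h_j$, and is controlled by the first bound of Lemma \ref{smooth}. The series converges because $\mathsf R$ is smooth in $\xi$. This proves \eqref{rem}, and with it the second part of (b).

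For (c), note that the covectors $\omega\,dt+k_z\,dz$ are the same in the two coordinate systems. Also $\tilde a-a$ and $\tilde u-u$ are $O(\epsilon)$. Hence, for $k_y=k_\xi=0$ and on the support of $h_j$, the principal symbol of $\Psi(a-u)\partial_z-\mathsf N_j\Psi(\partial_t+a\partial_z)$ is
\[
i\Psi(a-u)k_z\,\big(1-\chi_f(\omega,k_z,0)\big)+\epsilon k_z\,\mathsf r ,
\]
with $\mathsf r$ a bounded symbol of order $0$.

Choose a symbol $\chi_s(\omega,k_y,k_z)$ of order $0$ supported in $\Z_s$, where $k_y=\epsilon k_S$. For large frequencies we take it homogeneous, and equal to $1-\chi_f(\omega,k_z,0)$ when $k_y=0$. A homogeneous symbol of order $1$ that vanishes at $k_y=0$ is a combination of $k_{y_1}$ and $k_{y_2}$ with coefficients of order $0$. The function paired with $h_j$ in (c) is therefore
\[
\Psi(a-u)\,\partial_z\chi_s(D)U_j+\mathsf R_1\partial_{y_1}U_j+\mathsf R_2\partial_{y_2}U_j+\mathsf R_3\,\epsilon\partial_zU_j+\mathsf R_0U_j ,
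\]
with each $\mathsf R_i$ of order $0$. The last four terms are controlled by \eqref{rem} and by $L^2$ boundedness. The first contributes
\[
\Big\langle\partial_z\chi_s(D)U_j,\int\Psi(a-u)h_j\,dv\Big\rangle,
\]
which is $O(\E_j^2)$ by the second bound of Lemma \ref{smooth}.
\end{proof}

\subsection{The energy estimate}

Let $\E=\|w\|+\|G\|$, so that $\sum\E_j^2\le C\E^2$. The energy is
\[
\mathcal Q=\|h\|^2-\langle PU,U\rangle=\|w\|^2+\langle nU,U\rangle+\delta^2\|\nabla U\|^2 .
\]
Pair \eqref{heq} with $h$. Integration by parts gives
\[
\langle\Psi(\partial_t+u\partial_\parallel)U,h\rangle=\langle(\partial_t+u\partial_\parallel)U,PU\rangle=O\big(\|U\|^2+\delta^2\|\nabla U\|^2\big).
\]
By \eqref{rem}, we also have $\langle\epsilon\ee\cdot\nabla U,h\rangle=O(\E^2)$. Hence
\begin{equation}\label{energy}
\gamma\mathcal Q=\sum_j\langle\Psi(a-u)\partial_zU_j,h_j\rangle+O(\E^2).
\end{equation}
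Multiplying \eqref{heq} by $\zeta_j$ gives
\[
\T h_j=\gamma w_j+\Psi(\partial_t+a\partial_z)U_j-\epsilon\ee\cdot\nabla U_j+O_{L^2}(\E_j).
\]
Apply $\mathsf N_j$ and pair with $h_j$. By parts (b) and (c) of Lemma \ref{fast}, identity \eqref{energy} becomes
\begin{equation}\label{final}
\gamma\Big(\mathcal Q+\sum_j\langle\mathsf N_jw_j,h_j\rangle\Big)=O(\E^2).
\end{equation}
At each $(t,x)$, the Cauchy-Schwarz inequality gives
\[
\|h\|_{L^2_v}\le\|w\|_{L^2_v}+\sqrt{n_1}\,|U|\le q\big(\|w\|_{L^2_v}^2+nU^2\big)^{1/2}.
\]
By Lemma \ref{fast}(a), the sum in \eqref{final} thus has modulus at most $(1-c_1)\mathcal Q$. We conclude that
\[
c_1\gamma\|w\|^2\le C\big(\|w\|^2+\|G\|^2\big).
\]
For large $\gamma$, this proves Proposition \ref{lin}. \qed

\begin{rque}
For a plane wave in a homogeneous plasma, with phase velocity outside the window, \eqref{final} holds with a single multiplier and with right side zero. So every growing wave has its phase velocity in the window. Condition \eqref{H} thus expresses the absence of growing waves for all values of $\delta/\epsilon$, together with the uniform absence of marginal waves inside the window.
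\end{rque}

\section*{Annex}

\subsection*{Scaling of system (S)}

Let $m_i$ and $e$ be the mass and charge of an ion, and $T_e$ the electron temperature in energy units. Let $L_*$, $B_*$ and $N_*$ be the typical length, magnetic field and density. We measure velocities in units of $v_*=(T_e/m_i)^{1/2}$, time in units of $L_*/v_*$, and the potential in units of $T_e/e$. This gives \eqref{S} with
\[
\epsilon=\frac1{L_*}\,\frac{m_iv_*}{eB_*},\qquad \delta=\frac1{L_*}\Big(\frac{\varepsilon_{\rm vac}T_e}{N_*e^2}\Big)^{1/2},
\]
where $\varepsilon_{\rm vac}$ is the permittivity of the vacuum.

\subsection*{Symbolic calculus}

We use the Kohn-Nirenberg quantization $\Op$. Each statement below involves only finitely many seminorms.

In Lemma \ref{smooth}, $S(\Lambda)$ is the class of symbols all of whose derivatives are $O(\Lambda)$. All our weights are temperate, uniformly in $\epsilon$ and $\delta$. Operators with symbols in $S(1)$ are bounded on $L^2$. If $p_i\in S(\Lambda_i)$, then $\Op(p_1)\Op(p_2)\in\Op S(\Lambda_1\Lambda_2)$. If moreover $\nabla_\kk p_1\in S(\Lambda_1')$, then the composition formula with first order remainder gives
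\[
\Op(p_1)\Op(p_2)-\Op(p_1p_2)\in\Op S(\Lambda_1'\Lambda_2).
\]
See \cite[Chapter 4]{Zw}.

In Lemma \ref{fast} we use the classes $S^l_{1,0}$, with uniform bounds in space. They are invariant under diffeomorphisms which, together with their inverses, have bounded derivatives of all positive orders. Principal symbols transform as functions on the cotangent bundle \cite[Chapter 2]{Ku}. Finally, for $p\in S(1)$ we have $\|p(X,\hbar D)\|_{L^2\to L^2}\le\sup|p|+o(1)$ as $\hbar\to0$, uniformly on bounded sets of symbols \cite{Zw}.

\end{document}
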